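\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Irreducibility of Spectral Riemann Surfaces]{Irreducibility of
Spectral Riemann Surfaces of Multidimensional Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L+zV$ be a family of Schr\"odinger operators on a closed connected
Riemannian manifold of dimension $d\geq 2,$ where $V$ is a real smooth
potential and $z$ is a complex coupling constant. The Bender--Wu
principle predicts that, in the absence of symmetry, all eigenvalues
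$E_j(z)$ are branches of one analytic function. We prove this for almost
every $V$ and for Baire generic $V$: the spectral Riemann surface
$$ \{(z,E)\in\C^2:\; E\in \Sp(L+zV)\} $$
is irreducible. For almost every $V$ and all large $j,$ the levels $E_j$
and $E_{j+1}$ are joined at a branching point which is closer to the real
axis than any fixed power of $1/j.$
\end{abstract}

\maketitle

\section{Introduction}

In 1969 C. Bender and T. Wu \cite{BW} discovered that the energy levels
of a given parity of the quartic oscillator are analytic continuations of
one another in the coupling constant. In the physical literature this is
regarded as a generic property of quantum systems: levels which are not
kept apart by a symmetry should be the sheets of a single Riemann
surface, joined at branching points that lie near the avoided crossings
(see \cite{BFH,He} and the references there). The aim of this paper is to
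prove that principle for Schr\"odinger operators in every dimension
$d\geq2.$

Let $M$ be a smooth closed connected Riemannian manifold with
\begin{equation}
\label{1.1} d=\dim M\geq 2.
\end{equation}
We study the family $L+zV,$ $z\in\C,$ acting in $L^2(M),$ where
\begin{equation}
\label{1.2} L=-\Delta+q,\qquad q,V\in C^\infty(M).
\end{equation}
All potentials are real--valued, and $C^\infty(M)$ denotes the space of
real smooth functions. The metric and $q$ are arbitrary but fixed. We
write $\|V\|=\max|V|.$

The spectrum of $L+zV$ is discrete. For real $z$ we list it, with
multiplicities, as $E_1(z)\leq E_2(z)\leq\cdots.$ For complex $z$ every
eigenvalue $E$ lies in the numerical range, so
\begin{equation}
\label{1.3} |\im E|\leq\|V\|\,|\im z|,\qquad
\re E\geq E_1(0)-\|V\|\,|z|.
\end{equation}
By Rellich's theorem (\cite{Kato}, Chapter VII, Theorem 3.9), the
eigenvalues for real $z$ can also be listed by functions $\lambda(z),$
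each holomorphic in a neighborhood of $\R.$ We call these functions
{\em real branches}, and we identify those which coincide identically.

The {\em spectral Riemann surface} of the family is the set
\begin{equation}
\label{1.4} G=G(V)=\{(z,E)\in\C^2:\; E\in\Sp(L+zV)\}.
\end{equation}

\begin{prop}
\label{prop1} The set $G$ is an analytic curve in $\C^2$ which contains
no line $z=\mathrm{const}.$ The graph of each real branch lies in exactly
one irreducible component of $G.$ Near a point with real $z,$ a component
is the union of the graphs of those real branches that it contains.
\end{prop}

\begin{proof}
Let $(z_0,E_0)\in G,$ and take the Riesz projection of $L+zV$ for a small
circle around $E_0.$ For $z$ near $z_0$ the restriction of $L+zV$ to its
range is similar to a holomorphic matrix function (\cite{Kato}, Chapter
VII, Section 1). The characteristic polynomial $\chi(z,E)$ of this matrix
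is monic in $E$ and defines $G$ near $(z_0,E_0).$

If $z_0\in\R,$ then $\chi$ is a product of factors $E-\lambda(z)$ with
real branches $\lambda.$ This holds for real $z,$ and hence for all $z$
near $z_0.$ Finally, the graph of $\lambda$ over a thin complex
neighborhood of $\R$ is a connected smooth curve. Therefore a component
which contains an open piece of this graph contains all of it.
\end{proof}

The Bender--Wu principle is the assertion that $G$ is {\em irreducible}.
It cannot hold for every $V,$ since a symmetry of the pair $(L,V)$ may
split $G$ (see Section \ref{DISCUSSION}). The problem is whether it holds
for a typical $V.$

In dimension one much is known. F. W. Sch\"afke proved irreducibility
within a symmetry class for the Mathieu equation (see \cite{MSW80}), and
H. Volkmer \cite{V04} studied further eigenvalue problems from this point
of view. P. Djakov and B. Mityagin \cite{DM06} proved irreducibility for a
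class of tri--diagonal matrices. The statement of Bender and Wu for the
quartic oscillator was proved by A. Eremenko and A. Gabrielov \cite{EG1};
other polynomial potentials are treated in \cite{EG2,AG}.

But what happens if $d\geq 2?$ The proofs just mentioned use an ordinary
differential equation or a three--term recurrence. Moreover, in those
problems the high levels are well separated, so that only finitely many of
them branch over a bounded set of $z.$ Neither tool is available in higher
dimensions. There it is not even clear that an eigenvalue cannot escape to
infinity at a finite complex $z.$ For periodic operators W. Liu
\cite{Liu} has recently proved, in all dimensions, that the Bloch variety
is irreducible modulo periodicity. His parameter is the quasimomentum, and
its translations by the dual lattice, which are essential in the proof,
have no analogue for a coupling constant. To our knowledge, the problem
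for the family (\ref{1.2}) has been open in every dimension $d\geq2.$

By a {\em random potential} we mean a series
\begin{equation}
\label{1.5} V=V_0+\sum_{k=1}^\infty\xi_k\psi_k
\end{equation}
which converges in $C^\infty(M)$ almost surely. Here $V_0\in C^\infty(M),$
the functions $\psi_k$ span a dense subspace of $C^\infty(M),$ and the
$\xi_k$ are independent real random variables, each having a density. An
example is a Gaussian series in the eigenfunctions of $L$ with positive,
rapidly decreasing variances. Our main result reads as follows.

\begin{thm}
\label{main} Suppose that (\ref{1.1}) and (\ref{1.2}) hold.

(a) For a random potential (\ref{1.5}) the surface $G(V)$ is irreducible
with probability one. The eigenvalues $E_j(z)$ are then simple for all
$z>0,$ and each of them is an analytic continuation of $E_1(z).$

(b) With probability one there is $C>0$ with the following property. For
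every $p>0$ and all $j\geq j_0(V,p),$ the levels $E_j$ and $E_{j+1}$ are
interchanged at a branching point $\zeta_j$ such that
\begin{equation}
\label{1.6} C^{-1}j^{4/d}\leq\re\zeta_j\leq Cj^{4/d},\qquad
|\im\zeta_j|\leq j^{-p}.
\end{equation}

(c) The surface $G(V)$ is irreducible for all $V$ in a dense $G_\delta$
subset of $C^\infty(M).$
\end{thm}

The proof has three parts. In Section \ref{SHEETS} we show that a
component of $G$ with finitely many sheets would force a sum of
eigenvalues to be affine in $z$ (Theorem \ref{sheets}). In Section
\ref{BRANCHING} we join all sufficiently high levels to each other. For
large $z$ these levels live near the minimum of $V,$ where they are given
by the quantum Birkhoff normal form. We follow the state with $a$ quanta
in the slowest mode, and show that it passes through so many other levels
that every high gap nearly closes for some $a$ and $z.$ Cauchy's estimates
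turn each of these avoided crossings into a branching point. The result is
a sufficient condition for irreducibility (Proposition \ref{criterion}).
In Section \ref{GENERIC} we check that this condition holds almost surely,
and complete the proof of Theorem \ref{main}.

\section{A lower bound for the number of sheets}
\label{SHEETS}

In this section $V$ is an arbitrary real potential.

\begin{thm}
\label{sheets} Every irreducible component $\Gamma$ of $G$ contains a real
branch. If it contains only finitely many real branches
$\lambda_1,\ldots,\lambda_N,$ then there are constants $b,c$ such that
\begin{equation}
\label{2.1} \lambda_1(z)+\cdots+\lambda_N(z)=bz+c,\qquad z\in\R.
\end{equation}
\end{thm}

\begin{proof}
Let $\Gamma_z=\{E:(z,E)\in\Gamma\}.$ We count each point of $\Gamma_z$
with its multiplicity as a root of the reduced local Weierstrass
polynomial of $\Gamma.$ By (\ref{1.3}), only finitely many points of
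$\Gamma_z$ lie in a half--plane $\re E\leq r.$ For $k\geq1$ let $-u_k(z)$
be the sum of the $k$ smallest real parts of points of $\Gamma_z.$ If
$\Gamma_z$ has fewer than $k$ points, we put $u_k(z)=-\infty.$

We claim that $u_k$ is subharmonic in $\C$ or identically $-\infty.$ Fix
$z_0,$ and take any $r$ such that the line $\re E=r$ misses
$\Sp(L+z_0V).$ In view of (\ref{1.3}), for $z$ near $z_0$ the points of
$\Gamma_z$ with $\re E<r$ are the roots of a monic polynomial in $E$ with
holomorphic coefficients.

If $u_k(z_0)>-\infty,$ choose $r$ so large that the degree of this
polynomial is at least $k.$ Near $z_0$ the function $u_k$ is then the
maximum of $-\re(E^{(1)}+\cdots+E^{(k)})$ over all choices of $k$ roots.
It is continuous, and outside a discrete set it is locally a maximum of
harmonic functions. Hence it is subharmonic near $z_0.$

If $u_k(z_0)=-\infty,$ then the degree is less than $k$ for every $r.$ By
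(\ref{1.3}), $u_k\leq C-r$ in a neighborhood of $z_0,$ where $C$ does not
depend on $r.$ Thus $u_k$ is upper semicontinuous at $z_0,$ and the
submean inequality at $z_0$ is trivial. The claim follows.

Now suppose that $\Gamma$ contains exactly $N$ real branches,
$0\leq N<\infty.$ By Proposition \ref{prop1}, for real $z$ the set
$\Gamma_z$ consists of $\lambda_1(z),\ldots,\lambda_N(z).$ So
$u_{N+1}=-\infty$ on $\R.$ The real line is not polar, and therefore
$u_{N+1}\equiv-\infty.$ In other words, every $\Gamma_z$ has at most $N$
points. Since $\Gamma\neq\emptyset,$ we obtain $N\geq1.$

The function $u_N$ is finite on $\R.$ Hence the set
$Z=\{z:u_N(z)=-\infty\}$ is polar, and by the above local description it
is closed. On $\C\setminus Z$ the sum $\sigma(z)$ of the $N$ points of
$\Gamma_z$ is holomorphic, and (\ref{1.3}) gives
\begin{equation}
\label{2.2} |\im\sigma(z)|\leq N\|V\|\,|\im z|.
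\end{equation}
A locally bounded harmonic function extends across a closed polar set
(\cite{Ra}, Section 3.6). So $\im\sigma$ is harmonic in $\C,$ and by
(\ref{2.2}) and Liouville's theorem $\im\sigma(z)=b\im z$ with $b\in\R.$
Then $\sigma(z)-bz$ is holomorphic and real--valued near $\R,$ which
implies (\ref{2.1}).
\end{proof}

{\em Remark.} The idea of controlling an eigenvalue function through its
imaginary part is due to J. Meixner and F. W. Sch\"afke (\cite{MS54},
Section 1.5). It is used in \cite{ADM}, Theorem 3 and Lemma 4, to show
that an entire eigenvalue function of a tri--diagonal family is a
polynomial. The functions $u_k$ allow us to apply this idea although
eigenvalues might escape to infinity. Subharmonicity is used in a similar
way in Aupetit's scarcity theorem (\cite{Au}, Chapter III).

\section{Branching points near the real axis}
\label{BRANCHING}

Adding a constant $c$ to $V$ transforms $G$ by the map
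$(z,E)\mapsto(z,E+cz).$ So we may suppose that $\min V=0.$ Throughout this
section we assume that the minimum is attained at only one point $x_0,$
and that in suitable normal coordinates at $x_0$
\begin{equation}
\label{3.1}
\begin{gathered}
V(x)=\frac14\sum_{i=1}^d\omega_i^2x_i^2+O(|x|^3),\qquad
0<\omega_1<\cdots<\omega_d,\\
\omega_1,\ldots,\omega_d \;\text{ are linearly independent over }
\mathbb{Q}.
\end{gathered}
\end{equation}
For $z>0$ we put $h=z^{-1/2},$ so that $h^2(L+zV)=h^2L+V.$ For
$\beta\in\Z_+^d$ we write $|\beta|=\sum\beta_i$ and
$n_\beta=\beta+(\frac12,\ldots,\frac12).$

We need the following description of semi--excited states. It was obtained
by J. Sj\"ostrand \cite{Sj} in $\R^d.$ The treatment of L. Charles and
S. V\~u Ng\d{o}c \cite{CV} covers closed manifolds and lower order terms
such as $h^2q.$

\begin{thm}[\cite{Sj,CV}]
\label{bnf} Under the condition (\ref{3.1}) there is a real smooth
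function
$$F(I,h)=\omega\cdot I+O(|I|^2+h^2),$$
defined near the origin of $\R^d\times\R,$ with the following property.
Fix a small $\varepsilon_0>0,$ and arrange the numbers $F(hn_\beta,h),$
$h|\beta|\leq\varepsilon_0,$ in a nondecreasing sequence
$F_1(h)\leq F_2(h)\leq\cdots.$ Then for every $N,$ as $h\to0,$
$$ h^2E_j(h^{-2})=F_j(h)+O(h^N) $$
uniformly in all $j$ such that $F_j(h)\leq h^{1/4}.$
\end{thm}

The Taylor series of $F$ gives a formal expansion
\begin{equation}
\label{3.2} h^{-1}F(hn,h)\sim\sum_{k=0}^\infty h^kP_k(n),\qquad
P_0(n)=\omega\cdot n,
\end{equation}
where $P_k$ is a polynomial of degree at most $k+1.$ Let $A(n)$ be the
homogeneous quadratic part of $P_1.$ For an integer $K\geq1$ we set
\begin{equation}
\label{3.3} \mu_\beta(h)=\sum_{k=0}^Kh^kP_k(n_\beta).
\end{equation}

Let $e_1=(1,0,\ldots,0).$ For a large integer $a$ put
$$ \alpha=ae_1,\qquad B_a=\{\beta\in\Z_+^d:\;|\beta|\leq3a\}, $$
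and arrange the numbers $\mu_\beta(h),$ $\beta\in B_a,$ in a nondecreasing
sequence $m_1(h)\leq m_2(h)\leq\cdots.$ In what follows $ha^2$ stays in a
fixed compact subset of $(0,\infty).$ The constants in $O(\cdot)$ may
depend on this subset and on $K.$ Uniformly in $\beta\in B_a$ we have
\begin{align}
\label{3.4} \mu_\beta(h)&=\omega\cdot n_\beta+ha^2A(\beta/a)+O(1/a),\\
\label{3.5} (h\partial_h)^i\mu_\beta(h)&=O(1),\qquad i=1,2.
\end{align}
By Taylor's formula, $h^{-1}F(hn_\beta,h)=\mu_\beta(h)+O(a^{-K})$ for
$\beta\in B_a.$ If $\beta\notin B_a$ and $h|\beta|\leq\varepsilon_0,$ then
$h^{-1}F(hn_\beta,h)\geq\frac52\omega_1a.$ Therefore, Theorem \ref{bnf}
implies
\begin{equation}
\label{3.6} hE_j(h^{-2})=m_j(h)+O(a^{-K})\qquad\text{if }\;
m_j(h)\leq2\omega_1a.
\end{equation}

We impose three more conditions. Let
$\Sigma=\{x\in\R_+^d:\omega\cdot x=\omega_1\}.$ This simplex is
parametrized by $x'=(x_2,\ldots,x_d).$
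\smallskip

(T) {\em Twist.} The number
$\kappa=\omega_1^{-1}\int_\Sigma(A(e_1)-A(x))\,dx'$ is not zero.
\smallskip

(S) {\em Separation.} Let $D_0=2d+20.$ For all integers $K\geq1$ and
$R\geq2$ the following holds if $a$ is large enough. Whenever
$\mu_\beta(h)=\mu_\alpha(h)$ with $h\in[a^{-2},Ra^{-2}]$ and
$\beta\in B_a\setminus\{\alpha\},$ we have
\begin{align}
\label{3.7} |h\partial_h(\mu_\beta-\mu_\alpha)(h)|&\geq a^{-D_0},\\
\label{3.8} |\mu_\gamma(h)-\mu_\alpha(h)|&\geq a^{-D_0}\qquad
\text{for all }\gamma\in B_a\setminus\{\alpha,\beta\}.
\end{align}

(N) {\em No real crossings.} The spectrum of $L+zV$ is simple for every
$z>0.$
\smallskip

We first show that in the normal form every high gap closes.

\begin{lem}
\label{cross} Suppose that (\ref{3.1}) and (T) hold. There is an integer
$R\geq2$ with the following property. For every $K$ and all sufficiently
large $j$ there are $a\asymp j^{1/d}$ and $h_*\in[a^{-2},Ra^{-2}]$ such
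that
\begin{equation}
\label{3.9} m_j(h_*)=m_{j+1}(h_*)=\mu_\alpha(h_*).
\end{equation}
The constants in the relation $a\asymp j^{1/d}$ do not depend on $K.$
\end{lem}

\begin{proof}
Let $R\geq2$ be arbitrary for the moment. For $s\in[1,R]$ and $h=sa^{-2}$
put
$$ \mathcal{N}_a(s)=\#\{\beta\in B_a:\;\mu_\beta(h)\leq\mu_\alpha(h)\}. $$
We claim that, for $a\geq a_0(K,R),$
\begin{equation}
\label{3.10} |\mathcal{N}_a(s)-c_0a^d-\kappa sa^{d-1}|\leq C_0a^{d-1},
\end{equation}
where $c_0=\int_\Sigma x_1\,dx'>0$ and $C_0$ depends only on $\omega.$

Write $\beta=(b,\beta').$ Let $x$ be the point of the plane
$\omega\cdot x=\omega_1$ with $x'=\beta'/a,$ and let
$$ b_0=ax_1+\frac{s}{\omega_1}\,(A(e_1)-A(x)). $$
We have $\omega\cdot(\beta-\alpha)=\omega_1(b-ax_1)$ and
$A(\beta/a)-A(x)=O(|b-ax_1|/a).$ So (\ref{3.4}) yields
$$ \mu_\beta-\mu_\alpha=\omega_1(b-b_0)+O\left(\frac{1+|b-b_0|}{a}\right).$$
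Thus, for large $a,$ the inequality $\mu_\beta\leq\mu_\alpha$ holds if
$b\leq b_0-1$ and fails if $b\geq b_0+1.$ All points $(b,\beta')$ with
$0\leq b\leq b_0+1$ belong to $B_a,$ because for them
$\omega_1|\beta|\leq\omega\cdot\beta\leq\omega_1a+O(1).$

Hence a given $\beta'$ contributes $b_0+\theta,$ $|\theta|\leq2,$ to
$\mathcal{N}_a(s)$ if $b_0\geq0,$ and contributes nothing if $b_0\leq-1.$
There are $O(a^{d-2})$ values of $\beta'$ with $ax_1=O(1),$ and each of
them contributes $O(1).$ It follows that
$$ \mathcal{N}_a(s)=\sum_{\beta':\,x_1\geq0}(b_0+\theta)+O(a^{d-2}). $$
We compare these sums with integrals over $\Sigma.$ The sum of the terms
$ax_1+\theta$ differs from $c_0a^d$ by at most $C(\omega)a^{d-1}.$ The sum
of the terms $b_0-ax_1$ is $\kappa sa^{d-1}+O(a^{d-2}).$ This proves
(\ref{3.10}).

Now choose $R$ so that $|\kappa|(R-1)>2C_0+dc_0+1.$ Suppose that
$\kappa>0.$ For large $a,$ each of the intervals
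$$ \left[c_0a^d+(\kappa+C_0)a^{d-1},\;\;
c_0a^d+(\kappa R-C_0)a^{d-1}\right) $$
overlaps the next one. So every large $j$ belongs to one of them, and then
$a\asymp j^{1/d}.$ By (\ref{3.10}),
$\mathcal{N}_a(1)\leq j<\mathcal{N}_a(R).$ This means that
$\mu_\alpha\leq m_j$ for $s=1$ and $\mu_\alpha\geq m_{j+1}$ for $s=R.$ If
$\kappa<0,$ the same holds with $s=1$ and $s=R$ interchanged.

By continuity, $\mu_\alpha=(m_j+m_{j+1})/2$ at some point $h_*.$ Since
$\mu_\alpha$ is itself one of the numbers $m_i,$ this gives (\ref{3.9}).
\end{proof}

Under the condition (N) the true eigenvalues must avoid this crossing. The
next lemma shows that they cannot do so without a branching point.

\begin{lem}
\label{branch} Suppose that (\ref{3.1}), (T), (S) and (N) hold, and let
$D\geq D_0$ be an integer. For every sufficiently large $j$ there is a disc
$$ U=\{z:|z-z_*|<\rho\},\qquad z_*\asymp j^{4/d},\quad \rho=O(j^{-D/d}),$$
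with $z_*$ real, on which $E_j$ and $E_{j+1}$ continue as the two roots of
a monic quadratic polynomial with holomorphic coefficients. The
discriminant of this polynomial has a zero $\zeta_j\in U$ of odd order.
The constants in the relation $z_*\asymp j^{4/d}$ do not depend on $D.$
\end{lem}

\begin{proof}
Let $K=3D+8,$ and take $a$ and $h_*$ from Lemma \ref{cross}. Put
$$ z_*=h_*^{-2}\asymp a^4,\qquad \delta=a^{-D},\qquad
\rho=\frac{\delta}{2\|V\|}. $$
By (\ref{3.9}) there is $\beta\in B_a\setminus\{\alpha\}$ with
$\mu_\beta(h_*)=\mu_\alpha(h_*).$ By (\ref{3.8}) all other numbers
$\mu_\gamma(h_*)$ are at distance at least $\delta$ from
$\mu_\alpha(h_*).$ Notice that $m_{j+2}\leq2\omega_1a,$ because
$\mu_{\alpha+e_1}=\mu_\alpha+\omega_1+O(1/a).$ So we may apply (\ref{3.6})
to the indices $j-1,\ldots,j+2.$ It gives
\begin{equation}
\label{3.11} E_{j+1}(z_*)-E_j(z_*)=O(a^{2-K})=O(a^{-3D-6}),
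\end{equation}
and shows that all other eigenvalues of $L+z_*V$ are at distance at least
$2\delta$ from $E_j(z_*).$

The distance from the circle $|E-E_j(z_*)|=\delta$ to the spectrum of the
self--adjoint operator $L+z_*V$ is greater than $\delta/2.$ Hence this
circle lies in the resolvent set of $L+zV$ for all $z\in U,$ and it
encloses exactly two eigenvalues $E_\pm(z).$ For real $z\in U$ these are
$E_j(z)$ and $E_{j+1}(z).$ Their discriminant
$\mathcal{D}=(E_+-E_-)^2$ is holomorphic in $U,$ and
$|\mathcal{D}|\leq4\delta^2.$

Assume that all zeros of $\mathcal{D}$ in $U$ have even order. Then
$\mathcal{D}=g^2,$ where $g$ is holomorphic in $U$ and $|g|\leq2\delta.$
By (N), the function $g$ does not vanish on $U\cap\R.$ So we may choose
its sign in such a way that
$$ g(z)=E_{j+1}(z)-E_j(z)\qquad\text{for all }z\in U\cap\R. $$
Let $r=a^{-2D-3};$ then $r\leq\rho/2$ for large $a.$ We expand $g$ at
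$z_*.$ The terms of odd order cancel in the sum $g(z_*+r)+g(z_*-r),$ so
Cauchy's estimates and (\ref{3.11}) imply
\begin{equation}
\label{3.12} g(z_*+r)+g(z_*-r)\leq2g(z_*)+6\delta\,(r/\rho)^2
=O(a^{-3D-6}).
\end{equation}

On the other hand, let $z=z_*\pm r$ and $h=z^{-1/2}.$ Then
$|\log(h/h_*)|\asymp ra^{-4}.$ By (\ref{3.5}), each $\mu_\gamma$ changes
only by $O(ra^{-4})=o(\delta)$ between $h_*$ and $h.$ So $m_j(h)$ and
$m_{j+1}(h)$ are still $\mu_\alpha(h)$ and $\mu_\beta(h),$ in some order.
From (\ref{3.7}), (\ref{3.5}) and Taylor's formula in the variable
$\log h$ we get
$$ |\mu_\beta(h)-\mu_\alpha(h)|\geq c\,\delta\,ra^{-4},\qquad c>0. $$
Now (\ref{3.6}) yields, with some $c'>0,$
$$ g(z_*\pm r)\geq c'\delta\,ra^{-2}-O(a^{2-K})
=c'a^{-3D-5}-O(a^{-3D-6}). $$
For large $a$ this contradicts (\ref{3.12}).
\end{proof}

\begin{prop}
\label{criterion} If (\ref{3.1}), (T), (S) and (N) hold, then $G$ is
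irreducible.
\end{prop}

\begin{proof}
By (N), the real branches restricted to $(0,\infty)$ are precisely the
functions $E_j.$ Let $\Gamma_j$ be the component of $G$ which contains the
graph of $E_j.$ By Lemma \ref{branch}, for $j\geq j_0$ a loop in $U$ that
encloses $\zeta_j$ and no other zero of $\mathcal{D}$ interchanges $E_j$
and $E_{j+1}.$ Hence $\Gamma_j=\Gamma_{j_0}$ for all $j\geq j_0.$

Suppose that $G$ has a component $\Gamma\neq\Gamma_{j_0}.$ Then the set
$J=\{j:\Gamma_j=\Gamma\}$ is finite. By Theorem \ref{sheets}, it is not
empty, and $\sum_{j\in J}E_j(z)$ is an affine function of $z>0.$ But
Theorem \ref{bnf} shows that $E_j(z)/\sqrt z$ has a finite positive limit
as $z\to+\infty,$ namely the $j$-th smallest of the numbers
$\omega\cdot n_\beta.$ This is a contradiction.
\end{proof}

\section{Generic potentials}
\label{GENERIC}

In this section we show that a random potential satisfies the conditions
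of Proposition \ref{criterion}. We start with (S). The point of the next
lemma is that the exponent $D_0$ does not depend on the order $K$ of the
normal form.

\begin{lem}
\label{separ} Let $K\geq1,$ and let $P_k(n;t),$ $0\leq k\leq K,$ be
polynomials in $n$ of degree at most $k+1,$ whose coefficients are smooth
functions of $t$ in an open subset of $\R^N.$ Suppose that
$P_0=\omega(t)\cdot n,$ and that $t\mapsto(\omega(t),A(t))$ is a
submersion, where $A$ is the quadratic part of $P_1.$ Then for almost
every $t$ the functions (\ref{3.3}) satisfy (S) for this $K$ and all $R.$
\end{lem}

\begin{proof}
Fix $R.$ By the implicit function theorem and Fubini's theorem, we may
suppose that $t$ varies in a closed cube $Q\subset\R^N,$ and that its
coordinates $t_\nu,$ $\nu\in\Z_+^d,$ $1\leq|\nu|\leq2,$ are the
coefficients of the polynomial $\omega\cdot n+A(n).$

Put $I_\beta=hn_\beta.$ Then $h\mu_\beta=p(I_\beta,h;t),$ where $p$ is a
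polynomial in $(I,h),$ and
\begin{equation}
\label{4.1} \frac{\partial p}{\partial t_\nu}=I^\nu+r_\nu(I,h;t).
\end{equation}
Here $r_\nu$ is a linear combination, with bounded coefficients, of
monomials $I^{\nu'}h^l$ with $l\geq1$ or $|\nu'|\geq3.$ Let
$h\in[a^{-2},Ra^{-2}];$ then $|I_\beta|=O(1/a)$ for $\beta\in B_a.$

For distinct $\beta,\gamma\in B_a\setminus\{\alpha\}$ we put
$f_\beta=\mu_\beta-\mu_\alpha$ and consider the two maps
$$ \text{(i)}\quad\Psi(t,h)=(f_\beta,f_\gamma),\qquad\qquad
\text{(ii)}\quad\Psi(t,h)=(f_\beta,\;f_\beta+h\partial_hf_\beta). $$
If (\ref{3.7}) or (\ref{3.8}) fails at a zero of $f_\beta,$ then
$|\Psi|<a^{-D_0}$ for one of these maps.

We claim that for large $a$ and every unit vector $c=(c_1,c_2)$
\begin{equation}
\label{4.2} |\nabla_t(c\cdot\Psi)|\geq a^{-3}.
\end{equation}
We have $h\,c\cdot\Psi=\Lambda p,$ where the linear functional $\Lambda$
acts on monomials as follows:
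\begin{align*}
\text{(i)}\quad\Lambda(I^\nu h^l)&=h^l\left[c_1(I_\beta^\nu-I_\alpha^\nu)
+c_2(I_\gamma^\nu-I_\alpha^\nu)\right],\\
\text{(ii)}\quad\Lambda(I^\nu h^l)&=h^l\,\bigl(c_1+(|\nu|+l)c_2\bigr)
(I_\beta^\nu-I_\alpha^\nu).
\end{align*}
Let $\|\Lambda\|=\max_{1\leq|\nu|\leq2}|\Lambda(I^\nu)|,$ and notice that
$\Lambda(1)=0.$ In view of (\ref{4.1}), the claim (\ref{4.2}) will follow
once we prove that
\begin{equation}
\label{4.3} \|\Lambda\|\geq\mathrm{const}\cdot h^2,\qquad
\Lambda(r_\nu)=O(\|\Lambda\|/a).
\end{equation}

(i) By symmetry we may suppose that $|c_1|\geq1/\sqrt2.$ Choose $i$ and
$k$ with $\beta_i\neq\alpha_i$ and $\beta_k\neq\gamma_k.$ The polynomial
$(I_i-I_{\alpha,i})(I_k-I_{\gamma,k})$ has bounded coefficients. It
vanishes at $I_\alpha$ and $I_\gamma,$ and its modulus at $I_\beta$ is at
least $h^2.$ This gives the first estimate in (\ref{4.3}). Next, for any
$\nu',i,k,l$ the polynomial
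$$ I^{\nu'}(I_i-I_{\alpha,i})(I_k-I_{\beta,k})(I_l-I_{\gamma,l}) $$
vanishes at all three points. It differs from $I^{\nu'}I_iI_kI_l$ by
monomials of lower degree with coefficients $O(1/a).$ By induction on the
degree, $\Lambda(I^\nu)=O(\|\Lambda\|/a)$ for $3\leq|\nu|\leq K+1.$ Since
$h=O(a^{-2}),$ the second estimate follows.

(ii) Let $\eta=|I_\beta-I_\alpha|;$ then $\eta\geq h.$ We have
$I_\beta^\nu-I_\alpha^\nu=O(\eta a^{1-|\nu|}),$ and therefore
$\Lambda(r_\nu)=O(\eta/a^2).$ The largest of the numbers
$|I_\beta^\nu-I_\alpha^\nu|$ with $|\nu|=1$ is at least $\eta/\sqrt d.$
The differences with $|\nu|=2$ are the entries of the symmetric part of
the matrix $(I_\beta-I_\alpha)(I_\beta+I_\alpha)^T.$ The Hilbert--Schmidt
norm of this symmetric part is at least
$$ \eta\,|I_\beta+I_\alpha|/\sqrt2\;\geq\;\eta\,ha/\sqrt2\;\geq\;
\eta/(\sqrt2\,a). $$
One of the numbers $|c_1+c_2|$ and $|c_1+2c_2|$ is bounded below by an
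absolute constant. Hence $\|\Lambda\|\geq\mathrm{const}\cdot\eta/a,$ and
(\ref{4.3}) holds again.

Now let $\delta=a^{-D_0}.$ Fix $h,$ and divide $Q$ into cubes of side
$\ell\asymp a^{-5}.$ The second derivatives of $\Psi$ in $t$ are $O(a),$
so the differential of $\Psi$ varies by $O(a^{-4})$ on each cube. By
(\ref{4.2}), for each cube there is a two--dimensional plane such that
$$ |\Psi(t,h)-\Psi(t',h)|\geq\tfrac12a^{-3}|t-t'| $$
whenever $t,t'$ lie in the cube and $t-t'$ is parallel to that plane.
Thus the part of the cube where $|\Psi|\leq2\delta$ has volume
$O(\delta^2a^6\ell^{N-2}).$ Summing over the cubes, we obtain
\begin{equation}
\label{4.4} \operatorname{meas}\{t\in Q:\;|\Psi(t,h)|\leq2\delta\}
=O(\delta^2a^{16}).
\end{equation}

By (\ref{3.5}), $h\partial_h\Psi=O(1).$ Take a grid of $O(a/\delta)$
points in $[a^{-2},Ra^{-2}]$ with step at most $\delta/a$ in $\log h.$ If
$|\Psi(t,h)|<\delta$ for some $h,$ then $|\Psi|\leq2\delta$ at a point of
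the grid. By (\ref{4.4}), this happens for a set of $t$ of measure
$O(\delta a^{17}).$ There are $O(a^{2d})$ maps $\Psi,$ and
$\sum_aa^{2d+17-D_0}<\infty.$ The Borel--Cantelli lemma completes the
proof.
\end{proof}

\begin{lem}
\label{jets} For a random potential (\ref{1.5}), the function $V-\min V$
satisfies (\ref{3.1}), (T) and (S) with probability one.
\end{lem}

\begin{proof}
Since the span of the $\psi_k$ is dense and $M$ is compact, there is $N$
such that $x\mapsto(\psi_1(x),\ldots,\psi_N(x))$ is an embedding and the
span $\mathcal{W}$ of $\psi_1,\ldots,\psi_N$ realizes every $4$-jet at
every point of $M.$ We fix $\xi_k$ for $k>N.$ By Fubini's theorem, it is
enough to prove that
$$ V_t=W+\sum_{k=1}^Nt_k\psi_k $$
has the required properties for every $W\in C^\infty(M)$ and almost every
$t\in\R^N.$

The concave function $t\mapsto\min V_t$ is differentiable almost
everywhere. At a point of differentiability its gradient is equal to
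$(\psi_k(x))_{k\leq N}$ for every minimum point $x$ of $V_t.$ So the
minimum point is unique. By Sard's theorem, $V_t$ is a Morse function for
almost every $t.$ Hence, on an open set of full measure, $V_t$ has a
unique and nondegenerate minimum point $x_0(t),$ which depends smoothly on
$t.$

Let $\varphi\in\mathcal{W}$ have zero $1$-jet at $x_0(t).$ Adding a small
multiple of $\varphi$ to $V_t$ does not move the minimum point, and the
Hessian of $\varphi$ at that point can be arbitrary. So the Hessian of
$V_t$ at $x_0(t),$ written in a local orthonormal frame, is a submersion
as a function of $t.$ It follows that (\ref{3.1}) holds for almost every
$t.$

Fix $K,$ and let $T_K$ be the set of those $t$ for which, in addition,
$\omega\cdot m\neq0$ whenever $m\in\Z^d$ and $0<\sum|m_i|\leq6K.$ This is
an open set of full measure. Let us show that $P_0,\ldots,P_K$ extend to
smooth functions of $t\in T_K.$ After the substitution $x=h^{1/2}y,$ the
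operator $h^{-1}(h^2L+V_t-\min V_t)$ has a formal expansion
$$ -\Delta_y+\frac14\sum\omega_i^2y_i^2+\sum_{i\geq1}h^{i/2}H_i, $$
where $H_i$ is a polynomial in $(y,\partial_y)$ of degree at most $i+2.$
Its coefficients are smooth in $t,$ if the normal coordinates are chosen
locally smoothly in $t.$

The operator $H_i$ shifts the index $\beta$ of a Hermite function by at
most $i+2\leq3i$ in the $\ell^1$-norm. So the Rayleigh--Schr\"odinger
coefficients of the level $\omega\cdot n_\beta,$ up to the order $h^K,$
involve only denominators $\omega\cdot m$ with $0<\sum|m_i|\leq6K.$ They
are therefore smooth on $T_K.$ If (\ref{3.1}) holds, then the partial sums
of the Rayleigh--Schr\"odinger series give quasimodes (compare
\cite{Si83}). Comparing with Theorem \ref{bnf} for fixed $\beta,$ we see
that the coefficient of $h^k$ is $P_k(n_\beta).$ A polynomial of degree at
most $k+1$ is recovered linearly from its values at the points $n_\beta,$
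$|\beta|\leq k+1.$ This gives the required extension.

Next, $t\mapsto(\omega,A)$ is a submersion on $T_K.$ Indeed, adding
$s\varphi$ with $\varphi=x_i^2+O(|x|^5)$ changes $\omega_i^2$ by $4s$ and
leaves the other frequencies unchanged. Adding $s\varphi$ with
$\varphi=x_i^2x_k^2+O(|x|^5)$ does not change $\omega$ and $H_1,$ and adds
$sy_i^2y_k^2$ to $H_2.$ So it changes $P_1(n_\beta)$ by $s$ times the
expectation of $y_i^2y_k^2$ in the Hermite state $\beta.$ With
$n=n_\beta,$ this expectation is
$$ \frac{4n_in_k}{\omega_i\omega_k}\quad\text{if }i\neq k,\qquad\qquad
\frac{6n_i^2+3/2}{\omega_i^2}\quad\text{if }i=k. $$
Thus we can vary $\omega,$ and for fixed $\omega$ we can vary every
coefficient of $A.$

Now Lemma \ref{separ}, applied for each $K,$ shows that (S) holds for
almost every $t.$ For fixed $\omega,$ the number $\kappa$ is a linear
functional of $A.$ Since $d\geq2,$ this functional is not zero: consider
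$A(x)=x_2^2.$ Hence (T) holds for almost every $t$ as well.
\end{proof}

The condition (N) is a form of the non--crossing rule of J. von Neumann
and E. Wigner \cite{NW}. We prove it by a standard transversality argument
(compare \cite{Uh}).

\begin{lem}
\label{simple} A random potential (\ref{1.5}) satisfies (N) with
probability one.
\end{lem}

\begin{proof}
Fix $j$ and a compact interval $J\subset(0,\infty).$ We claim that every
$V^0\in C^\infty(M)$ has a neighborhood $\mathcal{U}$ and a number $N$
with the following property. Let $V\in\mathcal{U},$ $z\in J,$ and let
$u_1,u_2$ be orthonormal real eigenfunctions of $L+zV$ with the eigenvalue
$E_j(z).$ Then the vectors
\begin{equation}
\label{4.5} \left(\int_M\psi_k(u_1^2-u_2^2),\;\int_M\psi_ku_1u_2\right),
\qquad k=1,\ldots,N,
\end{equation}
span $\R^2.$

Otherwise there are $V_N\to V^0,$ points $z_N\in J$ and pairs of
eigenfunctions for which this fails. After a rotation of each pair we have
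$\int\psi_ku_1u_2=0$ for $k\leq N.$ These eigenfunctions are bounded in
$H^2(M).$ Along a subsequence they converge in $L^2(M)$ to orthonormal
eigenfunctions $u_1,u_2$ of some operator $L+zV^0,$ and
$\int\psi_ku_1u_2=0$ for all $k.$ Then $u_1u_2\equiv0,$ so one of these
functions vanishes on an open set. This contradicts unique continuation,
and the claim is proved.

Let $V_t=W+\sum_{k\leq N}t_k\psi_k,$ where $W$ is arbitrary. For $r\geq2$
let $X_r$ be the set of $(z,t)\in J\times\R^N$ such that
$V_t\in\mathcal{U}$ and the $j$-th eigenvalue of $L+zV_t$ has multiplicity
exactly $r.$ Near a point of $X_r,$ the corresponding group of $r$
eigenvalues is the spectrum of a smooth real symmetric matrix $S(z,t).$ At
that point
$$ \partial S_{il}/\partial t_k=z\int_M\psi_ku_iu_l, $$
where $(u_i)$ is an orthonormal basis of the eigenspace. At all nearby
points of $X_r$ the matrix $S$ is scalar, so these points satisfy the
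equations $S_{11}=S_{22}$ and $S_{12}=0.$ By (\ref{4.5}), these equations
define a manifold of dimension $N-1.$ Thus $X_r$ is covered by countably
many such manifolds, and its projection to $\R^N$ has measure zero.

By Fubini's theorem, the probability that $V\in\mathcal{U}$ and $E_j(z)$
is multiple for some $z\in J$ is zero. It remains to cover $C^\infty(M)$
by countably many sets $\mathcal{U},$ and to take the union over $j$ and
over a sequence of intervals $J$ exhausting $(0,\infty).$
\end{proof}

{\em Proof of Theorem \ref{main}.} By Lemmas \ref{jets} and \ref{simple}
and Proposition \ref{criterion}, with probability one (N) holds and $G$ is
irreducible. Call a point $(z,E)\in G$ {\em simple} if $E$ is an
algebraically simple eigenvalue of $L+zV.$ Near such a point $G$ is the
graph of a holomorphic function of $z.$ The points which are not simple
form an analytic subset of $G,$ given locally by
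$\partial\chi/\partial E=0.$ By (N) this subset is proper, so it is
discrete. Its complement in the irreducible curve $G$ is connected. Hence
the points $(1,E_1(1))$ and $(1,E_j(1))$ can be joined by a path of simple
points, and this proves (a). Part (b) follows from Lemma \ref{branch} with
$D>pd.$

To prove (c), let $\mathcal{O}_n$ be the set of those $V$ for which the
points $(1,E_j(1)),$ $j\leq n,$ are simple and can be joined to each other
by paths of simple points. A compact path of simple eigenvalues persists
under small bounded perturbations, so $\mathcal{O}_n$ is open. A random
potential belongs to $\mathcal{O}_n$ almost surely. We may take any $V_0$
in (\ref{1.5}), and let the $\xi_k$ be uniformly distributed on
arbitrarily small intervals around zero. Therefore $\mathcal{O}_n$ is
dense, and $\bigcap_n\mathcal{O}_n$ is a dense $G_\delta$ set.

If $V\in\bigcap_n\mathcal{O}_n,$ then all points of $G$ over $z=1$ are
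smooth and lie in one component. By Theorem \ref{sheets}, every component
contains a real branch, and hence a point over $z=1.$ So there is no other
component. \qed

\section{General discussion}
\label{DISCUSSION}

We end with an example, two consequences of Theorem \ref{main}, and some
questions that it does not answer.
\vspace{3mm}

1. {\it The condition (N) cannot be omitted.} Let $M$ be a flat torus,
$q=0$ and $V(-x)=V(x).$ The eigenvalues with odd eigenfunctions form an
analytic curve in $G.$ This curve does not contain the point $(0,0)\in G,$
so $G$ is reducible. On the other hand, suppose that $V$ has a unique
nondegenerate minimum at $0,$ with distinct frequencies. The submersion in
the proof of Lemma \ref{jets} uses only the even monomials $x_i^2$ and
$x_i^2x_k^2.$ So (\ref{3.1}), (T) and (S) hold for arbitrarily small even
perturbations of $V.$ For these potentials, Proposition \ref{criterion}
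shows that real crossings must occur.
\vspace{3mm}

2. {\it One level determines all the others.} Suppose that $G(V)$ is
irreducible, and let $L'+zV'$ be another family of the form (\ref{1.2}),
on any closed connected manifold. If the two families have a common real
branch, then
$$ \Sp(L+zV)\subset\Sp(L'+zV')\qquad\text{for all }z\in\C, $$
with equality if the second surface is irreducible too. Thus, within the
class of families with the properties in Theorem \ref{main}(a), the Taylor
coefficients of the ground state energy $E_1(z)$ at $z=0$ determine the
whole spectrum for all $z.$ In particular, they determine $d,$ the volume
of $M$ and the distribution of the values of $V,$ because for $s>0$
$$ \sum_je^{-\tau E_j(s/\tau)}\sim(4\pi\tau)^{-d/2}\int_Me^{-sV},
\qquad\tau\to+0. $$

3. {\it Convergence radii.} Under the conditions of Lemma \ref{branch},
let $R_j$ be the convergence radius at $z=0$ of the real branch which is
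equal to $E_j$ for $z>0.$ This branch cannot be holomorphic in the disc
$U,$ since then $\mathcal{D}$ would be a square there. Therefore, almost
surely,
$$ R_j\leq Cj^{4/d}\qquad\text{for all large }j. $$
We do not claim that this exponent is sharp.
\vspace{3mm}

4. The assumption $d\geq2$ enters through the condition (T). If $d=1,$
then $\Sigma$ is a point and $\kappa=0:$ the levels at the bottom of a
single well do not pass through each other.

Theorem \ref{main} is a statement about typical potentials, and it does
not decide irreducibility for a given one. The difficulty is the condition
(N), whose proof uses perturbations of $V$ from a dense subspace. For the
same reason our argument does not apply to the coupled anharmonic
oscillators $-\Delta+P(x)+zQ(x)$ in $\R^d,$ where $P$ is a positive
definite quartic form and $Q$ is a positive definite quadratic form.
{\em We conjecture that for almost every pair $(P,Q)$ their spectral
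Riemann surface has exactly two irreducible components, one for even and
one for odd eigenfunctions.}

\begin{thebibliography}{99}

\bibitem{ADM} J. Adduci, P. Djakov and B. Mityagin, Convergence radii for
eigenvalues of tri--diagonal matrices, arXiv:0901.4031.

\bibitem{AG} P. Alexandersson and A. Gabrielov, On eigenvalues of the
Schr\"odinger operator with a complex--valued polynomial potential,
Comput. Methods Funct. Theory {\bf 12} (2012), 119--144.

\bibitem{Au} B. Aupetit, {\em A Primer on Spectral Theory}, Springer, New
York, 1991.

\bibitem{BFH} C. M. Bender, A. Felski, N. Hassanpour, S. P. Klevansky and
A. Beygi, Analytic structure of eigenvalues of coupled quantum systems,
arXiv:1702.03839.

\bibitem{BW} C. M. Bender and T. T. Wu, Anharmonic oscillator, Phys. Rev.
{\bf 184} (1969), 1231--1260.

\bibitem{CV} L. Charles and S. V\~u Ng\d{o}c, Spectral asymptotics via the
semiclassical Birkhoff normal form, Duke Math. J. {\bf 143} (2008),
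463--511.

\bibitem{DM06} P. Djakov and B. Mityagin, Trace formula and spectral
Riemann surfaces for a class of tri--diagonal matrices, J. Approx. Theory
{\bf 139} (2006), 293--326.

\bibitem{EG1} A. Eremenko and A. Gabrielov, Analytic continuation of
eigenvalues of a quartic oscillator, Comm. Math. Phys. {\bf 287} (2009),
431--457.

\bibitem{EG2} A. Eremenko and A. Gabrielov, Irreducibility of some
spectral determinants, arXiv:0904.1714.

\bibitem{He} W. D. Heiss, The physics of exceptional points, J. Phys. A
{\bf 45} (2012), 444016.

\bibitem{Kato} T. Kato, {\em Perturbation Theory for Linear Operators},
2nd ed., Springer, Berlin, 1976.

\bibitem{Liu} W. Liu, Irreducibility of the Bloch variety for periodic
Schr\"odinger operators in arbitrary dimension, arXiv:2609.16763.

\bibitem{MS54} J. Meixner and F. W. Sch\"afke, {\em Mathieusche Funktionen
und Sph\"aroidfunktionen}, Springer, Berlin, 1954.

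\bibitem{MSW80} J. Meixner, F. W. Sch\"afke and G. Wolf, {\em Mathieu
Functions and Spheroidal Functions and Their Mathematical Foundations},
Lecture Notes in Math. 837, Springer, 1980.

\bibitem{NW} J. von Neumann and E. Wigner, \"Uber das Verhalten von
Eigenwerten bei adiabatischen Prozessen, Phys. Z. {\bf 30} (1929),
467--470.

\bibitem{Ra} T. Ransford, {\em Potential Theory in the Complex Plane},
Cambridge University Press, 1995.

\bibitem{Si83} B. Simon, Semiclassical analysis of low lying eigenvalues.
I. Non--degenerate minima: asymptotic expansions, Ann. Inst. H. Poincar\'e
Sect. A {\bf 38} (1983), 295--308.

\bibitem{Sj} J. Sj\"ostrand, Semi--excited states in nondegenerate
potential wells, Asymptotic Anal. {\bf 6} (1992), 29--43.

\bibitem{Uh} K. Uhlenbeck, Generic properties of eigenfunctions, Amer. J.
Math. {\bf 98} (1976), 1059--1078.

\bibitem{V04} H. Volkmer, On Riemann surfaces of analytic eigenvalue
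functions, Complex Var. Theory Appl. {\bf 49} (2004), 169--182.

\end{thebibliography}

\end{document}
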